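\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\roman*),topsep=2pt,itemsep=1pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\db}{\bar\partial}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Rational curves on families over $\IP^1$ with at most two singular fibres}
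\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:X\to\IP^1$ be a fibration of a projective manifold, or more generally of a compact K\"ahler manifold, with at most two singular fibres. We prove that a genus zero multisection passes through a general point of $X$, with no hypothesis on Chern classes. If there is at most one singular fibre, a section passes through a general point. If there are two, a section exists exactly when one of them has a component of multiplicity one. These statements follow from a structure theorem: up to bimeromorphic equivalence, $X$ is fibred in rationally connected varieties over a quotient $(T\times\IP^1)/\mu_n$.

The main tool is a vanishing theorem for holomorphic forms with values in the dual of a pseudo-effective line bundle. We prove it by enlarging the Dolbeault complex so that the curvature of the line bundle drops out of the Bochner identity.
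\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

We work over $\IC$. A \emph{fibration} is a surjective holomorphic map with connected fibres, and $\mu_n$ is the group of $n$th roots of unity. A \emph{cyclic multisection of degree $d$} of $\pi:X\to\IP^1$ is a holomorphic map $u:\IP^1\to X$ with $\pi(u(s))=s^d$. When $d=1$, it is a section.

Pieloch \cite{Pieloch} proved that a projective manifold $X$ with a map $\pi:X\to\IP^1$ that is submersive over $\IC$ is uniruled, and that $\pi$ has a section. When $\pi$ is only submersive over $\IC^\times$, he obtained a uniruling and a genus zero multisection provided that $c_1(X\smallsetminus\pi^{-1}(\infty))=0$. This hypothesis forces the smooth fibres to have vanishing first Chern class. We remove it, and we strengthen the conclusion in both cases.

\begin{thm}\label{thm:cover}
Let $X$ be a compact K\"ahler manifold and let $\pi:X\to\IP^1$ be a fibration that is submersive over $\IC^\times$. There is an $n\geq1$ such that a cyclic multisection of degree $n$ passes through a general point of $X$. In particular, $X$ is uniruled. If $\pi$ is submersive over $\IC$, then a section passes through a general point of $X$.
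\end{thm}

We also determine when a section exists. The only obstruction is the evident local one.

\begin{thm}\label{thm:section}
Let $\pi$ be as in Theorem \ref{thm:cover}. Then $\pi$ has a section if and only if $\pi^{-1}(0)$ has an irreducible component of multiplicity one. More generally, $\pi$ has a cyclic multisection of degree $d$ if and only if there is a holomorphic germ $u:(\IC,0)\to X$ with $\pi(u(s))=s^d$.
\end{thm}

Both theorems come from a description of $X$. If $\mu_n$ acts on a manifold $T$, we let it act diagonally on $T\times\IP^1$, and we map the quotient to $\IP^1$ by $[y,s]\mapsto s^n$. A point counts as rationally connected and not uniruled.

\begin{thm}\label{thm:structure}
Let $\pi$ be as in Theorem \ref{thm:cover}. There are a compact K\"ahler manifold $T$ that is not uniruled, a faithful holomorphic action of some $\mu_n$ on $T$, and a dominant meromorphic map over $\IP^1$,
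\[ X\rat (T\times\IP^1)/\mu_n, \]
whose general fibre is rationally connected. If $X$ is projective, so is $T$. If $\pi$ is submersive over $\IC$, then $n=1$.
\end{thm}

\begin{cor}\label{cor:one}
If $\pi$ has at most one singular fibre, then $X$ and the general fibre of $\pi$ have the same rational quotient. In particular, if $X$ is rationally connected, so is the general fibre. If the general fibre is not uniruled, then $X$ is bimeromorphic over $\IP^1$ to a product.
\end{cor}

The hypothesis on the singular fibres is used through the following vanishing theorem. Its case $p=\dim X$, $\sL=K_X$ says that $K_X$ is not pseudo-effective.

\begin{thm}\label{thm:vanishing}
Let $\pi$ be as in Theorem \ref{thm:cover} and let $\sL$ be a pseudo-effective line bundle on $X$. If $\tau\in H^0(X,\Omega_X^p\otimes\sL^{-1})$ satisfies $d\pi\wedge\tau=0$, then $\tau=0$.
\end{thm}

The proof of Theorem \ref{thm:vanishing}, and the proofs of the other statements for projective $X$, quote only published results. For non-projective $X$, we also quote two results from arXiv preprints: Ou's characterization of uniruled K\"ahler manifolds \cite{Ou} and, for Theorem \ref{thm:section} only, a projectivity criterion of Claudon and H\"oring \cite{CH}. They are stated in Section \ref{subsec:facts}.

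\begin{rem}
We compare these results with earlier work. For families with no singular fibre, the existence of a section is due to Seidel \cite{Seidel} and McDuff \cite{McDuff}. Their proofs and Pieloch's are symplectic. In \cite{Pieloch}, the curves of the uniruling are not shown to dominate $\IP^1$.

Viehweg and Zuo \cite[Theorem 0.2]{VZ} proved that a projective $X$ as in Theorem \ref{thm:cover} has Kodaira dimension $-\infty$. That it is uniruled is \cite[Conjecture 6.1]{Park}. This follows from \cite{VZ} and the non-vanishing theorem recently announced in \cite{OAI} (see also \cite{CP}, and \cite{OAIK} for the K\"ahler setting). However, uniruledness of $X$ says nothing about multisections when the fibres are themselves uniruled. For projective fibres that have a good minimal model, birational isotriviality over $\IC^\times$ is known from \cite{PS17}, which extends \cite{Kovacs,VZ}. We use neither non-vanishing nor abundance.

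Over an abelian variety, Church \cite{Church} proved structure theorems similar to Theorem \ref{thm:structure}, assuming the existence of good minimal models; see also Pietig \cite{Pietig} for K\"ahler manifolds. Church treats uniruled varieties by extending the theorem of Popa and Schnell \cite{PS14} to subsheaves of $\Omega^p_X$ that come from the rational quotient. We allow $p<\dim X$ in Theorem \ref{thm:vanishing} for the same purpose.
\end{rem}

\begin{rem}
The statements are sharp in the following respects.
\begin{enumerate}
\item Every pair $(T,\mu_n)$ as in Theorem \ref{thm:structure} occurs: resolve the singularities of $(T\times\IP^1)/\mu_n$, which lie over $0$ and $\infty$.
\item If $T$ is an elliptic curve and $\mu_n$ acts by translations, every multisection has degree divisible by $n$. If instead $\mu_2$ acts by $\pm1$, there are exactly four sections.
\item Three singular fibres cannot be allowed. Let $\mu_3$ act on an elliptic curve $E_1$ by complex multiplication and on an elliptic curve $E_2$ by translations. Then $(E_1\times E_2)/\mu_3\to E_1/\mu_3=\IP^1$ has three singular fibres, and its total space contains no rational curve.
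\end{enumerate}
Connectedness of the fibres is not needed in Theorem \ref{thm:cover}, since the finite part of the Stein factorization is of the form $s\mapsto s^e$, with $e=1$ if $\pi$ is submersive over $\IC$. We do not know whether \emph{every} point of a smooth fibre lies on a cyclic multisection.
\end{rem}

\subsection{Sketch of proof}

There are four steps.

\emph{The Koszul complex}: After blowing up the two singular fibres, $\eta=d\pi/\pi$ is a logarithmic $1$-form without zeros, so its Koszul complex is exact. This is also the starting point of \cite{Kovacs,VZ,PS14}. For $\tau$ as in Theorem \ref{thm:vanishing} and any $\lambda>0$, it gives a smooth form $\alpha$ of mixed type with $(\db+\lambda\eta\wedge)\alpha=\tau$.

\emph{The flat case}: Suppose that $\sL$ is unitary flat. The operator $\db+\lambda\eta\wedge$ then satisfies the K\"ahler identities for Higgs bundles \cite{Simpson}. Applying them to the solution of least norm produces a $(p-1,0)$-form $\sigma$ with $\lambda\eta\wedge\sigma=\tau$ and $\|\partial\sigma\|\leq\|\tau\|$. There is a bounded function $g$ with $\partial g=\gamma\eta$ and $\gamma>0$. Since $\tau$ is orthogonal to $\partial(g\sigma)$, we get $\int\gamma|\tau|^2=O(\lambda)$. So $\tau=0$.

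\emph{Absorbing the curvature}: For general $\sL$, the Bochner identity has a curvature term, which has no sign on forms of mixed type. In \cite{VZ,PS14}, one trivializes $\sL$ on a cyclic cover, and this requires a section of a power of $\sL$. We instead adjoin to the Dolbeault complex a formal $(1,0)$-form $\xi$, which behaves as if
\[ \db\xi=-i\theta\qquad\text{and}\qquad i\,\xi\wedge\bar\xi=\theta. \]
Here $\theta$ is a K\"ahler form close to the curvature of $\sL$. Adding $\xi$ to the connection makes it almost flat. By the mixed Hodge--Riemann relations, the enlarged complex still has a positive definite Hodge metric and satisfies the K\"ahler identities. The argument of the flat case then applies.

\emph{Cyclic base changes}: Theorem \ref{thm:vanishing} shows that $\pi$ is not constant on the general fibre $G$ of the rational quotient of $X$. Our hypothesis is preserved by the base changes $t=s^N$, and after one of them all further cyclic base changes of $G$ have rationally connected components. The minimal model program then shows that the general fibre of $G\to\IP^1$ has rationally connected components. This gives Theorem \ref{thm:structure}, and the theorem of Graber, Harris and Starr supplies the curves.

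\subsection{Structure of the exposition}

Part \ref{part:analysis} contains the analysis and the proofs of the main results. In Section \ref{sec:estimate}, we construct the enlarged complex and derive an $L^2$ estimate. In Section \ref{sec:vanishing}, we prove Theorem \ref{thm:vanishing}. In Section \ref{sec:main}, we deduce the other theorems, assuming two statements about projective varieties. Part \ref{part:birational} proves those statements, in Sections \ref{sec:basechange} and \ref{sec:lifting}. It is independent of Part \ref{part:analysis}.

\part{Hodge theory}\label{part:analysis}

Here we prove an estimate on complete K\"ahler manifolds and apply it on Zariski open subsets of $X$. Brackets of operators are graded commutators.

\section{An \texorpdfstring{$L^2$}{L2} estimate}\label{sec:estimate}

\subsection{Main result}

\begin{notn}\label{notn:setup}
\begin{enumerate}
\item Let $(M,\omega)$ be a complete K\"ahler manifold of dimension $m$.
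\item Let $E$ be a Hermitian holomorphic line bundle on $M$ with Chern connection $\nabla=\nabla'+\db$. Write $\nabla^2=i\Theta$, so that $\Theta$ is the curvature form of the dual of $E$.
\item Assume that $-\varepsilon\omega\leq\Theta\leq C\omega$ for some constants $\varepsilon,C>0$.
\item Let $\eta$ be a closed holomorphic $1$-form on $M$. It need not be bounded.
\end{enumerate}
\end{notn}

\begin{prop}\label{prop:estimate}
Let $1\leq p\leq m$. Let $\tau$ be an $E$-valued $(p,0)$-form and let $\alpha$ be an $E$-valued form of total degree $p-1$, both smooth and in $L^2$, with
\[ \db\alpha+\eta\wedge\alpha=\tau. \]
Then there is an $E$-valued $(p-1,0)$-form $\sigma\in L^2$ with $\nabla'\sigma\in L^2$ such that
\[ \eta\wedge\sigma=\tau\qquad\text{and}\qquad \|\nabla'\sigma\|^2\leq\|\tau\|^2+2m\varepsilon\|\alpha\|^2. \]
\end{prop}

It is essential for us that the bound does not involve $C$. The proof occupies the rest of this section.

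\subsection{The enlarged complex}

Let $A^{p,q}$ be the bundle of $E$-valued $(p,q)$-forms. Let $\{a,a'\}$ be the usual sesquilinear pairing of $E$-valued forms, which is $a\wedge\overline{a'}$ in a unitary frame of $E$.

\begin{con}\label{con:complex}
Set $\theta=\Theta+2\varepsilon\omega$. This is a K\"ahler form, and
\begin{equation}\label{eq:pinch}
\varepsilon\omega\leq\theta\leq(C+2\varepsilon)\omega.
\end{equation}
The map $\theta\wedge$ has constant rank on each $A^{p,q}$, so we have vector bundles
\[ N^{p,q}=A^{p,q}/\ker(\theta\wedge),\qquad \sV^{p,q}=A^{p,q}\oplus N^{p-1,q}. \]
A single superscript denotes the total degree. Since $\theta$ is closed, $\nabla'$ and $\db$ act on sections of $N$. For a section $x=(a,b)$ of $\sV^k$, a section $y=(a',b')$ of $\sV$, and a scalar form $\zeta$, define
\begin{align*}
\zeta\wedge x&=(\zeta\wedge a,\ (-1)^{\deg\zeta}\zeta\wedge b),\\
\delta'x&=(\nabla'a,\ a-\nabla'b),\\
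\delta''x&=(\db a-i\theta\wedge b,\ -\db b),\\
\{x,y\}&=\{a,a'\}+(-1)^k\,i\,\theta\wedge\{b,b'\}.
\end{align*}
These do not depend on the representatives of $b$ and $b'$. The operators $\delta'$ and $\delta''$ have bidegrees $(1,0)$ and $(0,1)$. The pairing sends $\sV^{p,q}\times\sV^{p',q'}$ to scalar forms of type $(p+q',q+p')$. We write $\delta=\delta'+\delta''$ and $L=\omega\wedge$.
\end{con}

In the language of the introduction, $(a,b)$ stands for $a+\xi\wedge b$.

\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item $[\delta',\zeta\wedge]=\partial\zeta\wedge$ and $[\delta'',\zeta\wedge]=\db\zeta\wedge$. In particular, $\delta'$ and $\delta''$ commute with $L$.
\item $(\delta'')^2=0$ and $[\delta',\delta'']=-2i\varepsilon L$.
\item $\{Lx,y\}=\{x,Ly\}$, and $d\{x,y\}=\{\delta x,y\}+(-1)^k\{x,\delta y\}$ for $x$ of degree $k$.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $(a,b)\mapsto(0,a)$ and $(a,b)\mapsto(\theta\wedge b,0)$ anticommute with multiplication by $1$-forms. So (i) follows from the Leibniz rule for $\nabla$. The equation $(\delta'')^2=0$ follows from $\db\theta=0$. Next,
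\begin{align*}
\delta'\delta''(a,b)&=(\nabla'\db a-i\theta\wedge\nabla'b,\ \db a-i\theta\wedge b+\nabla'\db b),\\
\delta''\delta'(a,b)&=(\db\nabla'a-i\theta\wedge a+i\theta\wedge\nabla'b,\ -\db a+\db\nabla'b).
\end{align*}
The sum is $i(\Theta-\theta)\wedge(a,b)$, which proves (ii). The first equation in (iii) is clear. For the second,
\begin{align*}
\{\delta x,y\}&=\{\nabla a,a'\}-i\theta\wedge\{b,a'\}-(-1)^ki\theta\wedge\big(\{a,b'\}-\{\nabla b,b'\}\big),\\
(-1)^k\{x,\delta y\}&=(-1)^k\{a,\nabla a'\}+(-1)^ki\theta\wedge\{a,b'\}+i\theta\wedge\big(\{b,a'\}-\{b,\nabla b'\}\big).
\end{align*}
The terms without derivatives cancel in the sum. What remains is $d\{a,a'\}+(-1)^ki\theta\wedge d\{b,b'\}$.
\end{proof}

\subsection{The Hodge metric}

Set $c_{p,q}=i^{p-q}(-1)^{(p+q)(p+q-1)/2}$. We use the linear form of the mixed Hodge--Riemann relations; see also \cite{DN}.

\begin{thm}[Timorin \cite{Timorin}]\label{thm:timorin}
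Let $p+q\leq m$, let $\omega_0,\dots,\omega_{m-p-q}$ be positive definite $(1,1)$-forms on $\IC^m$, and set $\Omega=\omega_1\wedge\dots\wedge\omega_{m-p-q}$. Multiplication by $\Omega$ is an isomorphism from $(p,q)$-forms to $(m-q,m-p)$-forms. If $b\neq0$ has type $(p,q)$ and $\omega_0\wedge\Omega\wedge b=0$, then $c_{p,q}\,\Omega\wedge b\wedge\bar b>0$.
\end{thm}

Call $x\in\sV^k$ \emph{primitive} if $k\leq m$ and $L^{m-k+1}x=0$. For the summand $N$, the next statement is an instance of the descent lemma of Hodge theory \cite{CKS}.

\begin{lem}\label{lem:polarized}
For $k\leq m$, the map $L^{m-k}:\sV^k\to\sV^{2m-k}$ is an isomorphism. If $x\in\sV^{p,q}$ is non-zero and primitive, with $p+q=k$, then $c_{p,q}\{L^{m-k}x,x\}>0$.
\end{lem}

\begin{proof}
The two summands of $\sV$ are preserved by $L$ and are orthogonal for the pairing. For the summand $A$, the statement is classical. For $k=0$, there is nothing more to prove, since $N^{-1}=N^{2m-1}=0$. For $k\geq1$, the composite
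\[ A^{k-1}\twoheadrightarrow N^{k-1}\xrightarrow{\ L^{m-k}\ }N^{2m-k-1}\xrightarrow{\ \theta\wedge\ }A^{2m-k+1} \]
is an isomorphism by Theorem \ref{thm:timorin}, and the last arrow is injective. So all three arrows are isomorphisms.

The element $x=(0,b)$ is primitive exactly when $\omega\wedge\theta\wedge\omega^{m-k}\wedge b=0$. Since $(-1)^k\,i\,c_{p,q}=c_{p-1,q}$, we have
\[ c_{p,q}\{L^{m-k}x,x\}=c_{p-1,q}\ \theta\wedge\omega^{m-k}\wedge\{b,b\}. \]
This is positive by Theorem \ref{thm:timorin}.
\end{proof}

\begin{con}\label{con:metric}
By Lemma \ref{lem:polarized}, $\sV$ has a Lefschetz decomposition into smooth subbundles. For $x$ primitive of type $(p,q)$, put $k=p+q$, $\ell=m-k$ and $e(x)=(-1)^{k(k+1)/2}i^{p-q}$. For $0\leq j\leq\ell$, define
\[ \Lambda L^jx=j(\ell-j+1)L^{j-1}x,\qquad *L^jx=e(x)\frac{j!}{(\ell-j)!}L^{\ell-j}x. \]
On $\sV^k$, we have $[\Lambda,L]=m-k$ and $*^2=(-1)^k$. For $x$ and $y$ of the same degree, define
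\[ \langle x,y\rangle\,\frac{\omega^m}{m!}=\{x,*y\}, \]
and declare different degrees to be orthogonal. Different bidegrees are orthogonal for reasons of type, and different Lefschetz summands are orthogonal by primitivity. On each summand, the form is positive by Lemma \ref{lem:polarized}, because $\overline{e(x)}=c_{p,q}$. So it is a Hermitian metric on $\sV$. The subbundles $A$ and $N$ are orthogonal. On $A$, we recover the usual metric, by Weil's formula for the Hodge star \cite[Proposition 1.2.31]{Huybrechts}.
\end{con}

In unitary frames for $\omega$ and $E$, the Hermitian vector space $\sV$ at a point, together with the action of $1$-forms on it, depends only on the value of $\theta$ at that point, and it does so continuously. By \eqref{eq:pinch}, these values lie in a compact set of positive definite forms. So there is a constant $C'$ such that
\begin{equation}\label{eq:symbol}
|\zeta\wedge x|\leq C'|\zeta|\,|x|
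\end{equation}
at every point of $M$, for all $1$-forms $\zeta$.

\subsection{K\"ahler identities}

Set
\[ D''=\delta''+\eta\wedge,\qquad D'=\delta'+\bar\eta\wedge. \]
Since $\eta$ is closed and holomorphic, Lemma \ref{lem:algebra} gives
\begin{equation}\label{eq:DD}
(D'')^2=0,\qquad [D',D'']=-2i\varepsilon L.
\end{equation}

\begin{lem}\label{lem:kahler}
The formal adjoints satisfy $(D')^*=i[\Lambda,D'']$ and $(D'')^*=-i[\Lambda,D']$.
\end{lem}

\begin{proof}
We follow the classical proof by Lefschetz decomposition \cite[Proposition 3.1.12]{Huybrechts}. Stokes' theorem and Lemma \ref{lem:algebra}(iii) give $\delta^*=-{*\delta*}$. Separating bidegrees,
\[ (\delta')^*=-{*\delta''*},\qquad (\delta'')^*=-{*\delta'*}. \]
Let $x$ be a primitive section of type $(p,q)$, and let $\ell=m-p-q$. Since $L^{\ell+1}\delta''x=0$, we can write $\delta''x=x_0+Lx_1$ with $x_0$ and $x_1$ primitive of types $(p,q+1)$ and $(p-1,q)$, where $x_0=0$ if $\ell=0$. For these types, $e(x)e(x_0)=i$ and $e(x)e(x_1)=-i$. The formulas of Construction \ref{con:metric} now give
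\begin{align*}
[\Lambda,\delta'']L^jx&=-jL^{j-1}x_0+(\ell-j+1)L^jx_1,\\
{*\delta''*}L^jx&=ijL^{j-1}x_0-i(\ell-j+1)L^jx_1.
\end{align*}
So $(\delta')^*=i[\Lambda,\delta'']$. In the same computation for $\delta'$, the products $e(x)e(x_0)$ and $e(x)e(x_1)$ change sign. So $(\delta'')^*=-i[\Lambda,\delta']$.

Taking commutators of these two identities with functions gives, for every $(1,0)$-covector $\zeta$,
\[ (\bar\zeta\wedge)^*=i[\Lambda,\zeta\wedge],\qquad(\zeta\wedge)^*=-i[\Lambda,\bar\zeta\wedge]. \]
Applying this pointwise with $\zeta=\eta$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:bochner}
Let $\beta$ be an $L^2$ section of $\sV^k$ such that the distributions $D''\beta$ and $(D'')^*\beta$ are in $L^2$. Then $D'\beta$ is in $L^2$, and
\[ \|D'\beta\|^2\leq\|D''\beta\|^2+\|(D'')^*\beta\|^2+2m\varepsilon\|\beta\|^2. \]
\end{cor}

\begin{proof}
By the Jacobi identity and Lemma \ref{lem:kahler},
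\[ [\Lambda,[D',D'']]=i[D'',(D'')^*]-i[D',(D')^*]. \]
By \eqref{eq:DD}, the left-hand side equals $-2i\varepsilon(m-k)$ on $\sV^k$. So
\[ [D',(D')^*]=[D'',(D'')^*]+2\varepsilon(m-k). \]
This proves the inequality for smooth $\beta$ with compact support.

The general case follows by the usual density argument; compare \cite[Chapter VIII, \S3]{DemaillyBook}. Since $\omega$ is complete, there are compactly supported smooth functions $0\leq\chi_\nu\leq1$ that are eventually $1$ on every compact set and satisfy $\sup|d\chi_\nu|\to0$. The commutators of $D''$ and $(D'')^*$ with $\chi_\nu$ are $\db\chi_\nu\wedge$ and $-(\db\chi_\nu\wedge)^*$. They do not involve $\eta$, and they tend to zero uniformly by \eqref{eq:symbol}. So $\chi_\nu\beta\to\beta$ in the graph norms of both operators. By Friedrichs' lemma, each $\chi_\nu\beta$ is in turn a limit in both graph norms of smooth sections with compact support. The inequality passes to the limit.
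\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
Consider the $L^2$ sections $\beta$ of $\sV^{p-1}$ that satisfy $D''\beta=(\tau,0)$ as distributions. They form a closed affine subspace, which contains $(\alpha,0)$. Let $\beta$ be its element of least norm. Then $\|\beta\|\leq\|\alpha\|$. Since $(D'')^2=0$, minimality makes $\beta$ orthogonal to $D''x$ for every smooth $x$ with compact support. That is, $(D'')^*\beta=0$. By Corollary \ref{cor:bochner},
\[ \|D'\beta\|^2\leq\|\tau\|^2+2m\varepsilon\|\alpha\|^2. \]
Let $\sigma$ be the component of $\beta$ in $A^{p-1,0}$. The component of $D''\beta$ in $A^{p,0}$ is $\eta\wedge\sigma$, so $\eta\wedge\sigma=\tau$. The component of $D'\beta$ in $A^{p,0}$ is $\nabla'\sigma$, so $\|\nabla'\sigma\|\leq\|D'\beta\|$.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

We now prove Theorem \ref{thm:vanishing}. The case $p=0$ is trivial, so let $1\leq p\leq m=\dim X$. Blowing up inside the fibres over $0$ and $\infty$, and pulling back $\sL$ and $\tau$, preserves the hypotheses. So we may work in the following setting.

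\begin{notn}
\begin{enumerate}
\item The reduced divisor $D=\pi^{-1}(\{0,\infty\})$ has simple normal crossings.
\item Set $\eta=d\pi/\pi$ and $E=\sL^{-1}$.
\item Fix a K\"ahler form $\omega_0$ on $X$ and a smooth Hermitian metric $h_0$ on $E$. Let $\Theta_0$ be the curvature form of the dual metric on $\sL$.
\item Fix a quasi-plurisubharmonic function $\varphi$ with $\Theta_0+i\partial\db\varphi\geq0$. It exists because $\sL$ is pseudo-effective.
\end{enumerate}
\end{notn}

\begin{lem}\label{lem:koszul}
For each $\lambda>0$, there is a smooth $E$-valued form $\alpha_\lambda$ of degree $p-1$ on $X$ with $\db\alpha_\lambda+\lambda\eta\wedge\alpha_\lambda=\tau$ on $X\smallsetminus D$.
\end{lem}

\begin{proof}
Consider the vector bundles $\sK^j=\Omega^j_X(\log D)(-D)\otimes E$. The holomorphic sections of $\sK^j$ are the $E$-valued holomorphic $j$-forms whose pull-back to every component of $D$ vanishes. The residue of $\eta$ along a component $D_i$ of $D$ is a non-zero integer. Taking residues in $\eta\wedge\tau=0$ shows that $\tau$ pulls back to zero on $D_i$. So $\tau$ is a section of $\sK^p$.

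The section $\eta$ of $\Omega^1_X(\log D)$ has no zeros on $D$, because of its residues. It has no zeros off $D$, because $\pi$ is a submersion there. Choose a smooth section $v$ of $T_X(-\log D)$ with $\eta(v)=1$. Any smooth $\sK^j$-valued $(0,q)$-form $x$ with $\eta\wedge x=0$ satisfies $x=\eta\wedge\iota_vx$. Define $\sK^{p-1-q}$-valued $(0,q)$-forms $a_q$ by
\[ a_0=\iota_v\tau,\qquad a_{q+1}=-\iota_v\db a_q. \]
Then $\eta\wedge a_0=\tau$. If $\eta\wedge a_q$ is $\db$-closed, then $\eta\wedge\db a_q=0$, and so $\eta\wedge a_{q+1}=-\db a_q$, which is again $\db$-closed. By induction, $\db a_q+\eta\wedge a_{q+1}=0$ for all $q$. Also $a_p=0$. So
\[ \alpha_\lambda=\sum_{q=0}^{p-1}\lambda^{-q-1}a_q \]
solves the equation. It is smooth on $X$ because $\sK^j\subset\Omega_X^j\otimes E$.
\end{proof}

We give $E$ weights that are bounded above, as in Demailly's work on forms with values in the dual of a pseudo-effective line bundle \cite{DemaillyFrobenius}.

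\begin{lem}\label{lem:metrics}
There is a constant $K$ with the following property. For each $\varepsilon>0$, there are a dense Zariski open subset $M\subset X\smallsetminus D$, a complete K\"ahler form $\omega$ on $M$, and a smooth function $\varphi_\varepsilon$ on $M$ such that
\begin{enumerate}
\item $\omega\geq\omega_0$ and $\vol(M,\omega)\leq2\vol(X,\omega_0)$,
\item $\varphi\leq\varphi_\varepsilon\leq K$, and
\item $(E,h_0e^{\varphi_\varepsilon})$ satisfies Notation \ref{notn:setup}(iii), with this $\varepsilon$ and some $C$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Demailly's regularization theorem \cite{Demailly92}, in the form of \cite[Theorem 3.2]{DP}. It gives quasi-plurisubharmonic functions $\psi_k$ decreasing to $\varphi$, with $\Theta_0+i\partial\db\psi_k\geq-\varepsilon_k\omega_0$ and $\varepsilon_k\to0$. Moreover, for each $k$ there is a composite of blow-ups with smooth centres $\widetilde X\to X$ on which $\psi_k$ is locally the sum of a smooth function and $\sum c_j\log|z_j|^2$. Here $c_j\geq0$, and the $z_j$ are local equations of the components of a global normal crossings divisor.

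Set $K=\sup\psi_1$, and take $\varphi_\varepsilon=\psi_k$ for some $k$ with $\varepsilon_k\leq\varepsilon$. After further blow-ups, there is a simple normal crossings divisor in $\widetilde X$ that contains the poles of $\psi_k$, the exceptional locus, and the preimage of $D$. Let $M$ be its complement. Let $\omega_P$ be a K\"ahler form of Poincar\'e type on $M$. It is complete, has finite volume, and dominates a K\"ahler form of $\widetilde X$. Set $\omega=\omega_0+\rho\,\omega_P$. By dominated convergence, (i) holds for $\rho>0$ small.

On $M$, we have $\Theta=\Theta_0+i\partial\db\varphi_\varepsilon\geq-\varepsilon\omega_0\geq-\varepsilon\omega$. The form $\Theta$ extends smoothly to $\widetilde X$, so it is bounded above by a multiple of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Consider the functions
\[ g=\frac{|\pi|^2}{1+|\pi|^2},\qquad\gamma=\frac{|\pi|^2}{(1+|\pi|^2)^2}. \]
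On $X\smallsetminus D$, both take values in $(0,1)$, and $\partial g=\gamma\eta$.

Fix $\lambda,\varepsilon>0$, and take $L^2$ norms with respect to the data of Lemma \ref{lem:metrics}. Since $\omega\geq\omega_0$, every smooth $E$-valued form $a$ on $X$ satisfies
\[ \|a\|^2\leq B(a)\coloneqq2e^K\vol(X,\omega_0)\sup_X|a|^2_{\omega_0,h_0}. \]
The number $B(a)$ does not depend on $\varepsilon$. Apply Proposition \ref{prop:estimate} to $\lambda\eta$, $\tau$ and $\alpha_\lambda$. We obtain $\sigma\in L^2$ with $\lambda\eta\wedge\sigma=\tau$ and
\[ \|\nabla'\sigma\|^2\leq B(\tau)+2m\varepsilon B(\alpha_\lambda). \]
Both $g\sigma$ and
\[ \nabla'(g\sigma)=\lambda^{-1}\gamma\tau+g\nabla'\sigma \]
are in $L^2$. Since $\tau$ is holomorphic of type $(p,0)$, the ordinary K\"ahler identity gives $(\nabla')^*\tau=i[\Lambda,\db]\tau=0$. Integrating by parts against the cut-off functions $\chi_\nu$, we find that $\nabla'(g\sigma)$ is orthogonal to $\tau$. So
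\[ \int_M\gamma|\tau|^2\,\frac{\omega^m}{m!}\leq\lambda\,\|\nabla'\sigma\|\,\|\tau\|. \]
The integrand on the left is $\gamma\,i^{p^2}\{\tau,\tau\}\wedge\omega^{m-p}/(m-p)!$. It can only decrease if we replace $\omega$ by $\omega_0$ and $\varphi_\varepsilon$ by $\varphi$. Therefore
\[ \int_X\gamma\,|\tau|^2_{\omega_0,h_0}\,e^{\varphi}\,\frac{\omega_0^m}{m!}\leq\lambda\,B(\tau)^{1/2}\big(B(\tau)+2m\varepsilon B(\alpha_\lambda)\big)^{1/2}. \]
The left-hand side depends on neither $\varepsilon$ nor $\lambda$. Letting $\varepsilon\to0$ and then $\lambda\to0$ shows that it is zero. Since $\gamma e^\varphi>0$ almost everywhere, $\tau=0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Rational quotients}\label{subsec:facts}

We list the known results that we use. A general point is one outside a proper analytic subset, and a very general point is one outside countably many. The general fibre of a meromorphic map is that of a resolution of its graph. Let $Y$ be a compact K\"ahler manifold.

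\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} There is a dominant meromorphic map $Y\rat R(Y)$ with rationally connected general fibre, where $R(Y)$ is a compact K\"ahler manifold that is not uniruled. This \emph{rational quotient} is unique up to bimeromorphic equivalence, and $R(Y)$ is projective if $Y$ is. It restricts to a proper submersion between dense Zariski open subsets, with projective fibres. Every dominant meromorphic map from $Y$ to a non-uniruled compact K\"ahler manifold factors through it \cite{Campana92,Campana04,KMM,GHS}. There is a relative version for morphisms of projective varieties \cite[IV.5]{Kollar}.
\item\label{R2} If $Y$ is not uniruled, then $K_Y$ is pseudo-effective. This is \cite{BDPP} for projective $Y$, and \cite[Theorem 1.1]{Ou} in general.
\item\label{R3} If one fibre of a proper submersion with K\"ahler total space and connected base is rationally connected, then all are. Indeed, the fibres then have $h^{2,0}=0$, so the family is locally projective, and \cite[IV.3.11]{Kollar} applies.
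\item\label{R4} A morphism from a projective manifold onto a smooth curve, with rationally connected general fibre, has a section \cite{GHS}. The section can be chosen to pass through any given point of a smooth fibre \cite{KMM}, \cite[IV.6.10]{Kollar}.
\item\label{R5} A fibration between compact K\"ahler manifolds with rationally connected general fibre is a projective morphism \cite[Theorem 1.1 and Corollary 4.2]{CH}.
\end{enumerate}

\begin{notn}
Given a non-constant holomorphic map $Y\to\IP^1$ and $N\geq1$, form the fibre product with $\IP^1\to\IP^1$, $s\mapsto t=s^N$. Let $Y_N$ be a $\mu_N$-equivariant projective resolution of it that is an isomorphism over $\IC^\times$. It is compact K\"ahler, possibly disconnected, and it maps to $\IP^1$ by $s$. If $X\to\IP^1$ is as in Theorem \ref{thm:cover}, then so is $X_N\to\IP^1$.
\end{notn}

The next two propositions are proved in Part \ref{part:birational}. Neither has a hypothesis on singular fibres.

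\begin{prop}\label{prop:basechange}
Let $G$ be a projective manifold and let $h:G\to\IP^1$ be non-constant. Suppose that every component of $G_N$ is rationally connected, for every $N$. Then $h=(h')^d$ for some $d\geq1$ and some fibration $h':G\to\IP^1$ with rationally connected general fibre.
\end{prop}

\begin{prop}\label{prop:lifting}
Let $\mu_n$ act on a projective variety $W$ and on a projective manifold $B$, and let $b\in B$ be a fixed point. Let $f:W\to B\times\IP^1$ be an equivariant surjective morphism with rationally connected general fibre. Then there is an equivariant morphism $u:\IP^1\to W$ with $f(u(s))=(b,s)$.
\end{prop}

\subsection{The structure theorem}

\begin{lem}\label{lem:horizontal}
Let $\pi:X\to\IP^1$ be as in Theorem \ref{thm:cover}. Then $\pi$ is not constant on the general fibre of the rational quotient $q:X\rat R(X)$.
\end{lem}

\begin{proof}
Otherwise $\pi$ is the pull-back of a meromorphic function on $R(X)$. Let $p=\dim R(X)$. The map $q$ is holomorphic on an open set $X^\circ$ whose complement has codimension at least two. The line bundle $q^*K_{R(X)}$ on $X^\circ$ extends to a line bundle $\sL$ on $X$: take the reflexive hull of its direct image from a resolution of the graph. By \ref{R2}, $\sL|_{X^\circ}$ has a singular metric with plurisubharmonic weights. These weights extend across the complement, so $\sL$ is pseudo-effective.

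Pulling back $p$-forms gives a non-zero section $\tau$ of $\Omega_X^p\otimes\sL^{-1}$ on $X^\circ$, which extends to $X$ by Hartogs' theorem. Since $R(X)$ has no non-zero $(p+1,0)$-forms, $d\pi\wedge\tau=0$. This contradicts Theorem \ref{thm:vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
\emph{Stabilizing the rational quotient}: Choose $N_0$ for which $\dim R(X_{N_0})$ is maximal. Set $Y=X_{N_0}$, with projection $\pi_Y:Y\to\IP^1$ and rational quotient $q_Y$. For each $k$, the manifold $Y_k$ is bimeromorphic to $X_{kN_0}$. By \ref{R1}, the map $Y_k\rat R(Y)$ factors through a dominant map $R(Y_k)\rat R(Y)$, which is generically finite by maximality. Let $G$ be a very general fibre of $q_Y$. By Lemma \ref{lem:horizontal}, $\pi_Y|_G$ is non-constant. The corresponding fibre of $Y_k\rat R(Y)$ is bimeromorphic to $G_k$. So, for every $k$, the components of $G_k$ are bimeromorphic to general fibres of $Y_k\rat R(Y_k)$. In particular, they are rationally connected.

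By Proposition \ref{prop:basechange}, $\pi_Y|_G=(h')^d$, where $h'$ has rationally connected general fibre. The integer $d$ is the number of components of the general fibre of $(q_Y,\pi_Y)$, so it does not depend on the very general $G$. The manifold $G_d$ has $d$ components, and each maps to $\IP^1$ with rationally connected general fibre. Set $N=dN_0$ and $T=R(X_N)$. We have shown that a very general fibre of $X_N\rat T$ maps onto $\IP^1$ with rationally connected general fibre. By \ref{R3}, the dominant map
\[ \Phi:X_N\rat T\times\IP^1 \]
has rationally connected general fibre.

\emph{Descending}: By uniqueness of the rational quotient, $\mu_N$ acts on $T$ by bimeromorphic maps. Replace $T$ by an equivariant projective resolution of the closure of the image of $T\rat T^N$, $y\mapsto(\zeta y)_{\zeta\in\mu_N}$. Then the action is holomorphic, and $\Phi$ is equivariant. Since $\mu_N$ acts freely on $T\times\IC^\times$, the induced map $X\rat(T\times\IP^1)/\mu_N$ has the same general fibres as $\Phi$. Let $N/n$ be the order of the kernel of the action on $T$. Dividing first by this kernel, and taking $s^{N/n}$ as the new coordinate, identifies the target with
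\[ Z=(T\times\IP^1)/\mu_n, \]
where $\mu_n$ acts faithfully on $T$. This proves the first two assertions.

For later use, note that $\Phi$ descends to a $\mu_n$-equivariant map
\begin{equation}\label{eq:product}
X_n\rat T\times\IP^1
\end{equation}
with rationally connected general fibre. Its first component is the rational quotient of $X_n$, because its general fibre is dominated by that of $X_N\rat T$.

\emph{One singular fibre}: Suppose that $\pi$ is submersive over $\IC$. We may apply the above to $\pi-1$. This gives a second map $X\rat Z'=(T'\times\IP^1)/\mu_{n'}$, where $Z'$ maps to $\IP^1$ by $[y,s]\mapsto1+s^{n'}$. On a general fibre of $\pi$, both $X\rat Z$ and $X\rat Z'$ induce the rational quotient. So the image of $X$ in $Z\times Z'$ is the graph of a bimeromorphic map $Z\rat Z'$ over $\IP^1$. Near $t=0$, the family $Z'$ is a product with fibre $T'$. Pulling back by $t=s^n$ therefore gives, over a small disc $\ID$, a bimeromorphic map
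\[ \psi:T\times\ID\rat T'\times\ID. \]
It is $\mu_n$-equivariant for the trivial action on $T'$.

The graph of $\psi$ is a proper modification of the manifold $T'\times\ID$. By Hironaka's Chow lemma, it is dominated near the central fibre by a sequence of blow-ups with smooth centres. So its exceptional divisors over $0\in\ID$ are uniruled. Since $T$ is not uniruled, the strict transform of $T\times\{0\}$ is not exceptional. Hence $\psi$ restricts to an equivariant bimeromorphic map $T\times\{0\}\rat T'\times\{0\}$. So $\mu_n$ acts trivially on $T$, and $n=1$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:cover} and Corollary \ref{cor:one}]
Let $x\in X_n$ be general, and let $G$ be the fibre through $x$ of the rational quotient $X_n\rat T$. It is a projective submanifold of $X_n$. By \eqref{eq:product}, the point $x$ lies on a smooth fibre of $G\to\IP^1$, and the general fibre of this map is rationally connected. By \ref{R4}, there is a section of $G\to\IP^1$ through $x$. Its composite with $X_n\to X$ is a cyclic multisection of degree $n$. If $\pi$ is submersive over $\IC$, then $n=1$. This proves Theorem \ref{thm:cover}.

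When $n=1$, the map \eqref{eq:product} exhibits $T$ as the rational quotient both of $X$ and of the general fibre of $\pi$. If that fibre is not uniruled, \eqref{eq:product} is bimeromorphic. This proves Corollary \ref{cor:one}.
\end{proof}

\subsection{The criterion for a section}

\begin{proof}[Proof of Theorem \ref{thm:section}]
The fibre $\pi^{-1}(0)$ has a component of multiplicity one if and only if $\pi$ has a local section at $0$. So it is enough to prove the second assertion, in which the ``only if'' direction is clear. A germ with $\pi(u(s))=s^d$ lifts to a local section of $X_d\to\IP^1$, and a section of $X_d\to\IP^1$ gives a cyclic multisection of $\pi$ of degree $d$. Replacing $X$ by $X_d$, we may assume that $d=1$. Let $X\rat Z=(T\times\IP^1)/\mu_n$ be as in Theorem \ref{thm:structure}.

\emph{Finding a fixed point}: The map $\pi$ is submersive along a non-empty open subset of $\pi^{-1}(0)$. The indeterminacy locus of $X\rat Z$ has codimension at least two, so some local section of $\pi$ at $0$ avoids it. This gives a local section of $Z\to\IP^1$ through a point $[y,0]$. Let $\mu_e$ be the stabilizer of $y$. The function $s^e$ is well defined and holomorphic on $Z$ near $[y,0]$, and $t=(s^e)^{n/e}$ there. Since $t$ vanishes to order one along the local section, $e=n$. So $y$ is fixed.

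Choose an equivariant modification $W\to X_n$, with $W$ a compact K\"ahler manifold, on which \eqref{eq:product} is holomorphic. Let $q:W\to T$ be the first component. It suffices to find an equivariant section of $W\to\IP^1$, since its composite with $W\to X$ descends to a section of $\pi$. If $X$ is projective, Proposition \ref{prop:lifting} provides one, and we are done.

\emph{Reducing the K\"ahler case to the projective case}: By \ref{R5}, $q$ has a relatively ample line bundle. Tensoring its translates, we may assume that it is $\mu_n$-linearized. So for a small invariant neighbourhood $U$ of $y$, there is an equivariant embedding
\[ q^{-1}(U)\subset U\times P\times\IP^1 \]
over $U\times\IP^1$, where $P$ is a projective space with a linear action. Let $T^\circ\subset T$ be a dense Zariski open subset over which $q$ is submersive and its fibres map onto $\IP^1$ with rationally connected general fibre.

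Choose coordinates at $y$ in which $\zeta\in\mu_n$ acts by $\operatorname{diag}(\zeta^{w_1},\dots,\zeta^{w_r})$, with all $w_j\geq1$. Choose a point $(c_1,\dots,c_r)\in T^\circ$ near $y$. The map $c(z)=(c_1z^{w_1},\dots,c_rz^{w_r})$ is equivariant. On a small disc $\ID$, it satisfies $c(0)=y$ and $c(\ID\smallsetminus\{0\})\subset T^\circ$. Taking the closure of the family $q^{-1}(c(z))\subset P\times\IP^1$, $z\neq0$, gives a flat family over $\ID$ whose central fibre is supported in $q^{-1}(y)$. It is classified by an equivariant holomorphic map from $\ID$ to the Hilbert scheme of $P\times\IP^1$.

Let $B$ be an equivariant resolution of the Zariski closure of the image of this map. The disc lifts equivariantly to $B$, so its centre goes to a fixed point $b$. Let $W'\subset B\times P\times\IP^1$ be the universal family. It is flat over $B$ with smooth connected general fibre, so it is a projective variety. The map $W'\to B\times\IP^1$ is smooth with rationally connected fibre over $(b',s)$, where $b'$ is the image of any $z\neq0$ and $s$ is general. So its general fibre is rationally connected. Proposition \ref{prop:lifting} gives an equivariant section that lies in $W'_b$, and hence in $q^{-1}(y)\subset W$.
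\end{proof}

\part{Birational geometry}\label{part:birational}

It remains to prove Propositions \ref{prop:basechange} and \ref{prop:lifting}. All varieties in this part are algebraic.

\section{Cyclic base changes}\label{sec:basechange}

We deduce Proposition \ref{prop:basechange} from two lemmas. For a variety $Z$ with a non-constant morphism to $\IP^1$, write $F_Z$ for the class of a fibre.

\begin{lem}\label{lem:notpsef}
Let $Z$ be a projective manifold with a non-constant morphism to $\IP^1$. Suppose that every component of every $Z_N$ is uniruled. Then for some $N$, a component of $Z_N$ has a smooth projective model $Z'\to\IP^1$ for which $K_{Z'}+F_{Z'}$ is not pseudo-effective.
\end{lem}

\begin{lem}\label{lem:product}
Let $Z$ be a projective manifold and let $h:Z\to\IP^1$ be non-constant. Suppose that no component of a very general fibre is uniruled and that $K_Z+F_Z$ is not pseudo-effective. Then $Z$ is birational over $\IP^1$ to a product $B\times\IP^1$.
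\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:basechange}]
Let $G\to C\to\IP^1$ be the Stein factorization of $h$. Let $G\rat Z\to C$ be the relative rational quotient, with $Z$ smooth and projective. Every component of $Z_N$ is dominated by a component of $G_N$. So it is rationally connected, and being of positive dimension, it is uniruled. Let $Z'$ be given by Lemma \ref{lem:notpsef}. The components of a very general fibre of $Z'\to\IP^1$ are birational to very general fibres of $Z\to C$, which are not uniruled. By Lemma \ref{lem:product}, $Z'$ is birational over $\IP^1$ to $B\times\IP^1$. The variety $B$ is rationally connected and not uniruled, so it is a point.

It follows that $\dim Z=1$, so $G\to C$ has rationally connected general fibre. It also follows that $\IC(s^N)\subset\IC(C)\subset\IC(Z')=\IC(s)$. By Galois theory, $\IC(C)=\IC(s^{N/d})$ for some divisor $d$ of $N$. So $C\cong\IP^1$, and $C\to\IP^1$ is the $d$th power map.
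\end{proof}

\subsection{Ramification over the two special fibres}

\begin{proof}[Proof of Lemma \ref{lem:notpsef}]
After blowing up, the reduced preimage $D$ of $\{0,\infty\}$ in $Z$ has simple normal crossings. Let $N$ be a common multiple of the multiplicities of the components of these two fibres. Set
\[ H=K_Z+D-\tfrac1NF_Z. \]

We first show that $H$ is not pseudo-effective. Let $\nu:V\to Z$ be a component of $Z_{2N}$, resolved so that the reduced preimage $D_V$ of $D$ has simple normal crossings. Logarithmic forms pull back to logarithmic forms, so $K_V+D_V-\nu^*(K_Z+D)$ is effective. The divisor $D_V$ is at most the sum of two fibres, and $2F_V\sim_\IQ\frac1N\nu^*F_Z$. So $K_V-\nu^*H$ is $\IQ$-linearly equivalent to an effective divisor. Since $V$ is uniruled, $K_V$ is not pseudo-effective. Hence neither is $H$.

Now let $\hat\nu:\hat Z\to Z$ be a component of the normalized base change by $t=s^N$. It is finite, and \'etale outside $D$. So $K_{\hat Z}+\hat D=\hat\nu^*(K_Z+D)$, where $\hat D$ is the reduced preimage of $D$. At a general point of a component of multiplicity $e$ over $0$, we have $t=z^e$ for a local coordinate $z$. Since $e$ divides $N$, the branches of $s^N=z^e$ are $z=\zeta s^{N/e}$ with $\zeta\in\mu_e$, and $s$ is a local coordinate on each. The same holds over $\infty$. So the fibres of $\hat Z$ over $0$ and $\infty$ are reduced divisors, $\hat D\sim2F_{\hat Z}$, and
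\[ K_{\hat Z}+F_{\hat Z}\sim K_{\hat Z}+\hat D-F_{\hat Z}\sim_\IQ\hat\nu^*H. \]
Let $Z'$ be a resolution of $\hat Z$. The push-forward of $K_{Z'}+F_{Z'}$ to $Z$ is $\IQ$-linearly equivalent to $(\deg\hat\nu)H$. So $K_{Z'}+F_{Z'}$ is not pseudo-effective.
\end{proof}

\subsection{A criterion for birational triviality}

The next proof is an argument of Noether--Fano type. We use the terminology of \cite{KM}.

\begin{proof}[Proof of Lemma \ref{lem:product}]
The pseudo-effective cone is closed, so $K_Z+cF_Z$ is not pseudo-effective for some rational $c>1$. Represent $cF_Z$ by a combination $\Delta$ of smooth fibres with coefficients in $(0,1)$. The pair $(Z,\Delta)$ is klt. By \cite[Corollary 1.3.3]{BCHM}, there is a $(K_Z+\Delta)$-minimal model program $Z\rat Y$ that ends with a Mori fibre space $Y\to B$. The variety $Y$ is $\IQ$-factorial.

We claim that $h$ induces a morphism $Y\to\IP^1$. Let $p:W\to Z$ and $q:W\to Y$ be any common resolution. Let $F$ be a general fibre of $h$, and let $F'$ be its strict transform on $Y$. We have
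\begin{align*}
K_W&=p^*K_Z+E_1,\\
p^*(K_Z+cF)&=q^*(K_Y+cF')+E_2,\\
q^*F'&=p^*F+E_3,
\end{align*}
where the $E_j$ are effective and $q$-exceptional. The support of $E_1$ contains every $p$-exceptional divisor, since $Z$ is smooth. The support of $E_2$ contains the strict transform of every divisor contracted by $Z\rat Y$, since each step is negative for $K_Z+\Delta\sim_\IQ K_Z+cF$. The third equation holds because $p^*F$ is the strict transform of $F'$. Together they give
\begin{equation}\label{eq:discrepancy}
K_W=q^*K_Y+E_1+E_2+cE_3.
\end{equation}
So $Y$ is terminal, and hence smooth in codimension two \cite[Corollary 5.18]{KM}.

Suppose that $Y\rat\IP^1$ is not a morphism. Then two general members of the pencil formed by the $F'$ meet. They are $\IQ$-Cartier and have no common component, so their intersection has a component $\Sigma$ of codimension two. At the generic point of $\Sigma$, the variety $Y$ is smooth and every member of the pencil passes through $\Sigma$. Choose $W$ so that it extracts the divisor obtained by blowing up this generic point. That divisor has discrepancy $1$, and its coefficient in $E_3$ is at least $1$. Then \eqref{eq:discrepancy} gives $1\geq c$, a contradiction. This proves the claim. In particular, $F'=F_Y$ is nef and Cartier.

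Let $Q$ be a general fibre of $Y\to B$. Since $-(K_Y+cF_Y)$ is ample on $Q$, so is $-K_Y$. Hence $Q$ is uniruled \cite{MM}. By our hypothesis on the fibres of $h$, the map $Q\to\IP^1$ is not constant. Since $Y\to B$ has relative Picard number one, $F_Y$ is relatively ample. So $Q\to\IP^1$ is finite, and $Q\cong\IP^1$. Finally,
\[ 2=-K_Y\cdot Q>c\,F_Y\cdot Q \]
forces $F_Y\cdot Q=1$. So $Y\to B\times\IP^1$ is birational.
\end{proof}

\section{Lifting invariant sections}\label{sec:lifting}

Proposition \ref{prop:lifting} follows from a known consequence of \cite{GHS}; compare \cite{GHMS,HX}. We include the short argument.

\begin{lem}\label{lem:lift}
Let $f:W\to Z$ be a surjective morphism of projective varieties with rationally connected general fibre. Let $\Gamma\subset Z$ be an irreducible curve that meets the smooth locus of $Z$. Then $f$ has a rational section over $\Gamma$.
\end{lem}

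\begin{proof}
We may assume that $W$ is smooth and, by \ref{R4}, that $k=\dim Z-1$ is positive. Choose $k$ hypersurface sections of large degree that contain $\Gamma$ and meet transversally at a general point of $\Gamma$. Join this $k$-tuple of equations to a general one by a line $S$ in the space of $k$-tuples. We obtain a family $\mathcal C\subset Z\times S$ over $S$. Its fibre over some $0\in S$ contains $\Gamma$, and $\mathcal C\to S$ is smooth of relative dimension one at the generic point of $\Gamma\times\{0\}$. By Bertini's theorem, the geometric generic fibre is an integral curve, and the pull-back of $f$ to it has rationally connected general fibre.

Apply \cite{GHS} over the algebraic closure of $\IC(S)$. After a finite base change $S'\to S$ with $S'$ smooth, the component of $\mathcal C\times_SS'$ that dominates $S'$ has a rational map to $W$ over $Z$. This component is a surface that contains a copy of $\Gamma$ and is smooth at its generic point. Since $W$ is proper, the rational map is defined at that point.
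\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lifting}]
The group $\mu_n$ acts freely over $\IC^\times$. So the map $W/\mu_n\to(B\times\IP^1)/\mu_n$ has the same general fibres as $f$, and its target is smooth over $\IC^\times$. Since $b$ is fixed, $\Gamma=(\{b\}\times\IP^1)/\mu_n$ maps isomorphically to $\IP^1/\mu_n$. By Lemma \ref{lem:lift}, it lifts rationally to $W/\mu_n$. Over $\IC^\times$, the variety $W$ is the pull-back of $W/\mu_n$ along $s\mapsto s^n$. So the lift pulls back to an equivariant rational map $u:\IP^1\rat W$ with $f(u(s))=(b,s)$. It is a morphism because $W$ is proper.
\end{proof}

\end{document}
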